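\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,theorem}
\usepackage[margin=2.5cm]{geometry}

\theorembodyfont{\itshape}
\theoremheaderfont{\scshape}
\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newenvironment{proof}{\noindent{\scshape Proof\ \ }}{\hfill$\square$\medskip}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cc}{\mathfrak c}
\newcommand{\qq}{\mathfrak q}
\newcommand{\ih}{\tfrac i2}

\title{{\huge A Proof of Conformal Selection Rules\\ for Critical Dense Loop Models}}
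\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pearce, Rasmussen and Zuber (2006) conjectured that the low-lying spectrum of the Temperley-Lieb Hamiltonian, in the sector with $d$ defects, is described by the Kac character $\chi_{1,d+1}$. For critical dense polymers ($\beta=0$), this follows from the selection rules proved by Morin-Duchesne (2011). In this paper, we prove it level by level, with the multiplicities, for every loop fugacity $-2<\beta\le 2$. No assumption is made on the Bethe roots. We bound the complex roots of all low-lying states, deduce that the scaled energies are quantised, and carry the degeneracies from $\beta=0$ to the whole interval by continuity.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves the conjecture of Pearce, Rasmussen and Zuber \cite{PRZ} on the conformal spectrum of dense loop models on the strip, in the sectors with a fixed number of defects. The Hamiltonian of these models is an element of the Temperley-Lieb algebra $TL_N(\beta)$. It also acts as the $U_q(sl_2)$-invariant XXZ chain, and its conformal content was predicted in that setting in \cite{ABBBQ,SB,PS}. According to the prediction, the lowest eigenvalues in the sector with $d$ defects form a ladder with spacing of order $1/N$. The bottom of the ladder is fixed by the central charge and the weight $\Delta_{1,d+1}$, and the degeneracies are the coefficients of a Virasoro character. We establish this for all $-2<\beta\le2$. The range includes percolation ($\beta=1$), the three-state Potts model ($\beta=\sqrt3$) and the Heisenberg antiferromagnet ($\beta=2$).

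For $\beta=0$ the model is a free fermion. Pearce and Rasmussen \cite{PR} found the possible eigenvalues and conjectured selection rules for their degeneracies, and Morin-Duchesne \cite{MD} proved these rules. For other values of $\beta$, the spectrum is known to be real \cite{MRRS}, but the characters have been obtained from numerical data \cite{PRZ,MRR} or from functional equations, under assumptions on the positions of the zeros of the eigenvalues \cite{KBP,DdV,MKP}.

Rigorous results on the Bethe ansatz concern selected states. Kozlowski \cite{Koz} treated the ground state and a class of real particle-hole solutions of the periodic chain, and the leading eigenvalues of the six-vertex model are studied in \cite{DKKMT}. Faulmann, G\"ohmann and Kozlowski \cite{FGK} matched a subset of the spectrum of the quantum transfer matrix with a conformal spectrum. To count degeneracies one must control every state, including those with complex roots. In another direction, conformal invariance was recently obtained for the six-vertex height function with $-1\le\Delta\le-\frac12$ or $\Delta$ small \cite{DKLM,ADHLM}, and for random-cluster interfaces with cluster weight between $1$ and $4$ \cite{OAI}. These results are about fields and curves, and we do not use them. To our knowledge, the spectrum in the link representation had not been determined for any $\beta\neq0$.

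Our proof does not classify the solutions of the Bethe equations. We show only that every limit of a scaled energy differs from the predicted bottom of the ladder by a rational number. An eigenvalue depends continuously on $\beta$, so it cannot leave the rung that it occupies at $\beta=0$, where \cite{MD} applies. Continuation from the free point goes back to Yang and Yang \cite{YY}. Our computation of the energy is a discrete form of the dilogarithm argument of \cite{KBP,DdV}. The main new ingredient is an a priori bound on the Bethe roots of an arbitrary state of low energy.

The paper is organised as follows. In section \ref{sec:rules}, we state the result and recall the case $\beta=0$. In section \ref{sec:xxz}, we attach to each eigenvalue two polynomial solutions of Baxter's equation and bound the transfer matrix. Section \ref{sec:roots} expresses the eigenvalue in terms of its own zeros and in terms of the Bethe roots. Comparing the two expressions gives the a priori bound in section \ref{sec:apriori}. The quantisation of the energy is proved in section \ref{sec:quant}. In section \ref{sec:deg}, we obtain the degeneracies and extend the result to the transfer matrix and to the irreducible modules. Two technical computations are left to appendices \ref{app:a} and \ref{app:b}.

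\section{Dense loop models and selection rules}\label{sec:rules}

\subsection{The algebra $TL_N(\beta)$ and the Hamiltonian}

The algebra $TL_N(\beta)$ has generators $U_1,\dots,U_{N-1}$, with $U_j^2=\beta U_j$, $U_jU_{j\pm1}U_j=U_j$ and $U_jU_k=U_kU_j$ for $|j-k|>1$. For $d\equiv N \bmod 2$, the standard module $V_N^d$ is spanned by the link states on $N$ points with $d$ defects. The algebra acts by concatenation, with a factor $\beta$ for each closed loop, and the result is zero if two defects are joined. We set
\[
H_N=-\sum_{j=1}^{N-1}U_j,\qquad \beta=2\cos\gamma,\qquad 0\le\gamma<\pi,\qquad \omega=\frac\pi\gamma .
\]
The eigenvalues of $H_N$ on $V_N^d$ are real \cite{MRRS}. We list them with multiplicity as $E_0\le E_1\le\dots$, so that each $E_j$ is a continuous function of $\gamma$.

\subsection{The conformal selection rules}

The central charge, the conformal weights and the velocity are
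\[
\cc=1-\frac{6\gamma^2}{\pi(\pi-\gamma)},\qquad
\Delta_{1,s}=\frac{((\pi-\gamma)s-\pi)^2-\gamma^2}{4\pi(\pi-\gamma)},\qquad
v=\frac{\pi\sin\gamma}{\gamma}.
\]
The bulk and boundary energies are collected in
\[
E_\infty=\frac v\pi\Big(\frac\pi2-2N I(\omega)-I(\omega/2)\Big),\qquad I(\omega)=\int_0^\infty(1-\tanh t\,\coth\omega t)\,dt .
\]
At $\gamma=0$ these are understood as limits: $v=\pi$ and $I(\infty)=\log 2$.

\begin{Definition}
The scaled energy of an eigenvalue $E$ is $\cE=\frac{N}{\pi v}(E-E_\infty)$. The levels of the sector with $d$ defects are the integers $n_0\le n_1\le\dots$ given by
\[
\sum_{j\ge0}\qq^{n_j}=\frac{1-\qq^{d+1}}{\prod_{n\ge1}(1-\qq^n)}=\qq^{\cc/24-\Delta_{1,d+1}}\,\chi_{1,d+1}(\qq).
\]
\end{Definition}

The following statement, conjectured in \cite{PRZ} for $0<\gamma<\pi$, is our main result.

\begin{Theorem}\label{thm:main}
Fix $d\ge0$ and $j\ge0$. As $N\to\infty$ with $N\equiv d\bmod 2$,
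\[
E_j=E_\infty+\frac{\pi v}{N}\Big(\Delta_{1,d+1}-\frac{\cc}{24}+n_j\Big)+o\Big(\frac1N\Big),
\]
uniformly for $\beta$ in compact subsets of $(-2,2]$.
\end{Theorem}

\subsection{The case $\beta=0$}

Let $S_n$ be the multiset of the sums $-2\sum_{k\in J}\cos(\pi k/N)$, where $J$ runs over the subsets of $\{1,\dots,N-1\}$ of size $n$. The degeneracy formulas proved in \cite{MD} say that, at $\beta=0$, the spectrum of $H_N$ on $V_N^d$ is the multiset difference $S_n\setminus S_{n-2}$, with $n=(N-d)/2$.

\begin{Proposition}\label{prop:free}
The expansion of theorem \ref{thm:main} holds at $\gamma=\pi/2$.
\end{Proposition}
\begin{proof}
Here $v=2$ and $E_\infty=1-2N/\pi$. The smallest element of $S_n$ is
\[
1-\frac{\cos((d-1)\pi/2N)}{\sin(\pi/2N)}=E_\infty+\frac{2\pi}{N}\Big(\frac{(d-1)^2}8-\frac1{24}\Big)+O(N^{-3}),
\]
and the bracket is $\Delta_{1,d+1}-\cc/24$. The other subsets $J$ are labelled by partitions, and the energy increases with the partition for the order of inclusion. A fixed partition of $r$ adds $r+o(1)$ to the scaled energy. Replacing $n$ by $n-2$ amounts to replacing $d$ by $d+4$, which raises the bracket by $d+1$. This gives the generating function of the $n_j$.
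\end{proof}

\section{The XXZ transfer matrix}\label{sec:xxz}

In this section $\gamma>0$ and $\omega$ is irrational. We write
\[
\sh u=\frac{\sinh\gamma u}{\sin\gamma},\qquad \ch u=\cosh\gamma u,\qquad z=\cosh2\gamma u .
\]
Note that $|\sh(x+iy)|^2=\sh^2x+\sin^2(\gamma y)/\sin^2\gamma$ and $\sh(u+i)\sh(u-i)=\sh^2u+1$.

\subsection{Diagonal boundaries}

Let $\mathsf R(u)$ be the symmetric six-vertex matrix with weights $\sh(u+i)$, $\sh u$ and $\sh i=i$. Let $\eta_\pm(u)=A_\pm e^{\gamma u}+B_\pm e^{-\gamma u}$ and
\[
\mathsf K^-={\rm diag}\big(\eta_-(u),\eta_-(i-u)\big),\qquad \mathsf K^+={\rm diag}\big(\eta_+(u+i),\eta_+(-u)\big).
\]
With inhomogeneities $\theta_j$ and $\bar u=u-\frac i2$, Sklyanin's transfer matrix on $(\mathbb C^2)^{\otimes N}$ is
\[
\mathbb T(u)={\rm tr}_0\;\mathsf K_0^+\,\mathsf R_{0N}(\bar u-\theta_N)\cdots \mathsf R_{01}(\bar u-\theta_1)\,\mathsf K_0^-\,\mathsf R_{01}(\bar u+\theta_1)\cdots\mathsf R_{0N}(\bar u+\theta_N).
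\]
Put
\[
\alpha(u)=\frac{\sh(2u+i)}{\sh 2u}\,\eta_+(u)\eta_-(u)\prod_{j=1}^N\sh(u+\ih-\theta_j)\sh(u+\ih+\theta_j).
\]
We use the following standard properties \cite{Skl,MaN}.
\begin{itemize}
\item[(T1)] The $\mathbb T(u)$ commute with each other and with $S^z$, and $\mathbb T$ is a polynomial in $z$ of degree at most $N+1$.
\item[(T2)] $\mathbb T(u)=\alpha(u)\,id$ at $u=\frac i2$ and at $u=\frac{i+i\omega}2$.
\item[(T3)] $\mathbb T(\theta_j+\frac i2)\,\mathbb T(\theta_j-\frac i2)=\alpha(\frac i2+\theta_j)\,\alpha(\frac i2-\theta_j)\,id$ for $j=1,\dots,N$.
\end{itemize}
The next lemma is a variant of the description of the spectrum in \cite{MaN}.

\begin{Lemma}\label{lem:converse}
Let the $\theta_j$ be positive and distinct. For any $\eta_\pm$, every polynomial $T$ in $z$ of degree at most $N+1$ that satisfies (T2) and (T3) is an eigenvalue of $\mathbb T$.
\end{Lemma}
\begin{proof}
The conditions (T3) are $N$ quadratic equations on the affine space of dimension $N$ defined by (T2). A solution at infinity would be a nonzero polynomial with $N+2$ distinct zeros, so there is none. Hence there are at most $2^N$ solutions. Each is isolated, and is therefore a limit of solutions for nearby parameters. It suffices to show that $\mathbb T$ has $2^N$ distinct joint eigenvalues for some, and thus for generic, $\eta_\pm$ and $\theta_j$.

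The coefficient of $z^{N+1}$ is proportional to $A_+A_-e^{i\gamma(2S^z+1)}+B_+B_-e^{-i\gamma(2S^z+1)}$. For generic $\eta_\pm$ it separates the values of $S^z$. As $\theta_N\to\infty$, the two matrices $\mathsf R_{0N}$ become diagonal and inverse to each other, up to scalars. After rescaling, $\mathbb T$ then tends to $\mathbb T_{N-1}\otimes id_2$. By induction on $N$, this limit has simple spectrum in each sector of $S^z$.
\end{proof}

\subsection{The double-row matrix and Baxter's equation}

For $\eta_\pm=e^{\pm\gamma u}$, the matrix $\mathbb T$ is $U_q(sl_2)$-invariant. Up to a similarity, it represents the double-row matrix of the loop model \cite{MeN,PRZ}. This is the element $\mathbf D(u)$ of $TL_N(\beta)$ obtained by closing the last strand of
\[
X_N(\bar u-\theta_N)\cdots X_1(\bar u-\theta_1)X_1(\bar u+\theta_1)\cdots X_N(\bar u+\theta_N),\qquad X_j(u)=\sh(u+i)-\sh(u)\,U_j .
\]
The module $V_N^d$ embeds in the spin chain \cite{MD}, so $\mathbf D$ satisfies (T1)--(T3) on $V_N^d$, with $\eta_+\eta_-=1$. Its degree is at most $N$, and its braid limit on $V_N^d$ is a scalar \cite{MeN,MDSA}:
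\begin{equation}\label{eq:braid}
\lim_{u\to+\infty}\mathbf D(u)/\sh^{2N}u=2\cos((d+1)\gamma).
\end{equation}
From now on, unless stated otherwise, $\theta_j=0$ and
\[
\alpha(u)=\frac{\sh(2u+i)}{\sh2u}\,\sh^{2N}(u+\ih).
\]
Expanding the product of the $X_j$ gives
\begin{equation}\label{eq:ham}
\mathbf D(u)=\alpha(u)\Big(id+\frac{2\pi}{iv}(u-\ih)H_N+O\big((u-\ih)^2\big)\Big).
\end{equation}
Each eigenvalue $E$ of $H_N$ is thus part of a joint eigenvalue $(E,T(u))$ of $H_N$ and $\mathbf D(u)$.

\begin{Proposition}\label{prop:TQ}
Let $(E,T)$ be a joint eigenvalue on $V_N^d$.
\begin{itemize}
\item[(a)] $T$ is a real polynomial in $z$, and $|T(x+\frac i2)|\le4\,|\sh(x+i)|^{2N}$ for all real $x$.
\item[(b)] Baxter's equation
\begin{equation}\label{eq:TQ}
T(u)Q(u)=\alpha(u)Q(u-i)+\alpha(-u)Q(u+i)
\end{equation}
has real polynomial solutions in $z$ of degrees $\frac{N-d}2$ and $\frac{N+d+2}2$.
\end{itemize}
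\end{Proposition}
\begin{proof}
The joint spectrum of a commuting family is continuous. So $T$ is a limit of eigenvalues $T_\theta$ with small, positive and distinct $\theta_j$.

(a) The polynomial $\sh^2(u)\,T_\theta(u)$ satisfies (T2) and (T3) for $\eta_\pm=\sh$. By lemma \ref{lem:converse} and a passage to the limit, $\sh^2(u)\,T(u)$ is an eigenvalue of the homogeneous matrix $\mathbb T(u)$ with $\eta_\pm=\sh$. For imaginary $u$, this matrix is real and symmetric, so $T$ is real. For $u=x+\frac i2$, the matrices $\mathsf R(x)/\sh(x+i)$ and $\mathsf K^-/\sh u$ are unitary, and the two entries of $\mathsf K^+$ have moduli at most $3|\sh u|$ and $|\sh u|$. This gives the bound.

(b) Let $Q$ have degree at most $N+1$. The difference of the two sides of \eqref{eq:TQ}, written for $T_\theta$, is a polynomial in $z$ of degree at most $2N+1$. It vanishes at the two points of (T2). By (T3), its vanishing at both points $\theta_j\pm\frac i2$ imposes at most one linear condition on $Q$. Under these $N$ conditions it has $2N+2$ zeros, so it is zero. The solutions thus form a space of dimension at least $2$. This persists as $\theta\to0$, and the space is real by (a). By \eqref{eq:braid}, the degree $M$ of a solution satisfies $\cos((N+1-2M)\gamma)=\cos((d+1)\gamma)$. Since $\omega$ is irrational, $N+1-2M=\pm(d+1)$.
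\end{proof}

That other boundary fields lead to the same Bethe equations was observed in \cite{ABBBQ}. The second polynomial solution is discussed in \cite{BGJN}, and unitarity at real rapidity is familiar from the study of quasilocal charges \cite{IMPZ}.

\section{The relation between eigenvalues and Bethe roots}\label{sec:roots}

In sections \ref{sec:roots} to \ref{sec:quant}, we fix $d$, a number $\gamma_1\in(\frac\pi2,\pi)$ and a number $\cE_{\max}$. We assume that $0<\gamma\le\gamma_1$, that $\omega$ is irrational, that $N$ is large, and that $(E,T)$ is a joint eigenvalue with $\cE\le\cE_{\max}$. The positive constants $C$ and $c$ depend only on $d$, $\gamma_1$ and $\cE_{\max}$. We write $u=x+iy$, $w=x'+iy'$ and
\[
\delta=\tfrac18(\pi/\gamma_1-1),\qquad \ell_N=\tfrac1\pi\log N,
\]
so that $\delta<\frac18$ and $\omega-1\ge8\delta$.

\subsection{The kernels}

Let $\Theta$ be the odd function, analytic outside $\{iy:|y|\ge\frac12\}$, with $e^{i\Theta(u)}=\sh(\frac i2-u)/\sh(\frac i2+u)$. For $x\ne0$, put
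\[
\vartheta(u)=-\Theta(u+\ih)-\Theta(u-\ih)=-2(\pi-\gamma)\,{\rm sgn}\,x+\tilde\vartheta(u),\qquad K=-\frac{\vartheta'}{2\pi}.
\]
Then $e^{i\vartheta(u)}=\sh(u+i)/\sh(u-i)$. These functions are $i\omega$-periodic on each half-plane, and $K$ is meromorphic with poles at $\pm i+i\omega\mathbb Z$. On the real line, $\vartheta(0^\pm)=\mp\pi$. We also need
\[
\lambda(u)=\log\Big|\frac{\sh(u+i)}{\sh(u-i)}\Big|,\qquad k(x)=\tfrac12\log(1+\sh^{-2}x),\qquad \rho_N(u)=\frac{N}{\cosh\pi u}.
\]
Finally, on the strip $|y|\le\frac12$, let $h$ be the sum of $\log|z+\cos\gamma|$ and a Poisson integral, chosen so that $h(x\pm\frac i2)=\log|\alpha(x+\frac i2)|$. For $\gamma<\frac\pi2$, $h$ is harmonic. For $\gamma>\frac\pi2$, it has logarithmic singularities at $\pm u_*$, where $u_*=i(\omega-1)/2$. The following facts are proved in appendix \ref{app:a}.

\begin{Lemma}\label{lem:kernels}
\begin{itemize}
\item[(a)] For $|x|\ge1$, $|\tilde\vartheta^{(j)}(u)|\le C_j|x|^{-1-j}$ and $|k^{(j)}(x)|\le C_j|x|^{-2-j}$. At a fixed distance from the poles of $K$, the functions $K$, $\lambda$ and their derivatives are bounded. For every $w$, $\int_{\mathbb R}|\re K(x-w)|\,dx\le1$, and the integral of $|\lambda(x-w)|$ over a unit interval is at most $C$.
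\item[(b)] $\int k=\pi-\gamma$. If $g,g''\in L^1$, then $g=k*\tilde g$ with $\|\tilde g\|_1\le C(\|g\|_1+\|g''\|_1)$. If $g$ is smooth with compact support, $|\tilde g(x)|\le C_g/(1+x^2)$.
\item[(c)] For $|y'|\le\frac\omega2$, the function $r_w(x)=k(x-x')-\frac12\log|1+\sh^{-2}(x-w)|$ is nonnegative. Its integrals over $[x'-1,x']$ and $[x',x'+1]$ are at least $c\min(1,|y'|)$.
\item[(d)] On the real line, $\vartheta*\rho_N=-2N\Theta$. For $\frac\delta2\le y\le\frac12+2\delta$,
\[
2N\log\Big|\frac{\sh(u-\frac i2)}{\sh(u+\frac i2)}\Big|+\int\lambda(u-x')\rho_N(x')\,dx'\le-cNe^{-\pi|x|}.
\]
\item[(e)] $\partial_y(h-\log|\alpha|)(\frac i2)=\frac{2\pi}vE_\infty$. For $0\le y\le\frac12$,
\[
h(u)-\log|\alpha(u)|=\int\log\Big|\frac{\sh(u-x'-i)}{\sh(u-x')}\Big|\rho_N(x')\,dx'+b(u),
\]
where $b$ does not depend on $N$, $|b|+|\nabla b|\le C/x^2$ for $|x|\ge1$, $\int_{\mathbb R}|b|\le C$ and $\int_0^\infty b=-\gamma/2$.
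\end{itemize}
\end{Lemma}

\subsection{The Bethe roots}

Let $Q$ be any nonzero real linear combination of the two solutions of proposition \ref{prop:TQ}. Its zeros $w$ on the cylinder $\mathbb C/i\omega\mathbb Z$ are the \emph{roots}. They are counted with multiplicity and represented with $|\im w|\le\frac\omega2$. The set of roots is stable under $w\mapsto-w$ and $w\mapsto\overline w$. There are $N+F_0$ roots, where $F_0=-d$ or $F_0=d+2$.

\begin{Definition}
Let $\nu=\sum_w\delta_w-\rho_N(x)\,dx$, a signed measure on the cylinder, and
\[
F(x)=\nu(\{\re w>x\}),\qquad G=k*F,\qquad \cN=1+\|G\|_\infty+\sum_w\min(1,|\im w|).
\]
\end{Definition}

The number $\cN$ measures how far the roots are from the real density $\rho_N$. Clearly $\cN\le CN$. Moreover $F(x)+F(-x)=F_0$ almost everywhere, so $G(x)+G(-x)=2G(0)=(\pi-\gamma)F_0$. An integration by parts and lemma \ref{lem:kernels}(b) give, for smooth $g$,
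\begin{equation}\label{eq:test}
\Big|\int g(\re w)\,d\nu(w)\Big|\le C\cN\big(|g(-\infty)|+\|g'\|_1+\|g'''\|_1\big).
\end{equation}

Define
\begin{equation}\label{eq:a}
a(u)=\frac{\alpha(-u)Q(u+i)}{\alpha(u)Q(u-i)},\qquad\text{so that}\qquad T(u)=\alpha(u)\frac{Q(u-i)}{Q(u)}\big(1+a(u)\big).
\end{equation}
Let $w$ be a root with $\re w\neq0$. If one of $w\pm i$ were a root, \eqref{eq:TQ} would make all the points $w+in$ roots, which is impossible for irrational $\omega$. Hence
\begin{equation}\label{eq:bethe}
Q(w\pm i)\ne0\qquad\text{and}\qquad a(w)=-1 .
\end{equation}
On the real line, $a=e^{iZ}$ with $Z$ real and continuous. By lemma \ref{lem:kernels}(d), for $|y|\le\delta$,
\begin{equation}\label{eq:Z}
\frac{Z'(u)}{2\pi}=\frac{a'(u)}{2\pi i\,a(u)}=\rho_N(u)+2K(2u)-\int K(u-w)\,d\nu(w).
\end{equation}

\begin{Lemma}\label{lem:a}
Let $J$ be a real interval of length $1$.
\begin{itemize}
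\item[(a)] $\int_J|Z'-2\pi\rho_N|\le C\cN$.
\item[(b)] If $\frac\delta2\le y\le\frac12+2\delta$ and $|y-\omega+1|\ge\frac\delta4$, then $\log|a(x+iy)|\le-cNe^{-\pi|x|}+V_y(x)$, where $V_y\ge0$ and $\int_JV_y\le C\cN$.
\end{itemize}
\end{Lemma}
\begin{proof}
For (a), replace each root by its real part in the integral of \eqref{eq:Z}. The result is $O(\cN)$ by \eqref{eq:test}. Putting a root back in its place changes the real part of the integral by at most $C\min(1,|\im w|)$ in $L^1(J)$. Indeed, for $|\im w|\le\delta/8$ we use the bound on $K'$, and otherwise the $L^1$ bound of lemma \ref{lem:kernels}(a).

For (b), $\log|a(u)|$ is the sum of the expression in lemma \ref{lem:kernels}(d) and of $\int\lambda(u-w)\,d\nu(w)-\lambda(2u)$. The condition on $y$ keeps $u-x'$, for real $x'$, away from the singularities of $\lambda$. The argument used for (a) then applies to $\lambda$.
\end{proof}

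We now introduce a function $Y$ that depends only on $T$:
\begin{equation}\label{eq:Y}
1+Y(u)=\frac{T(\frac i2+u)\,T(\frac i2-u)}{\alpha(\frac i2+u)\,\alpha(\frac i2-u)}=\big(1+a(\ih+u)\big)\big(1+a(\ih-u)\big).
\end{equation}
For real $x$, $1+Y(x)=|T(x+\frac i2)/\alpha(x+\frac i2)|^2$.

\begin{Lemma}\label{lem:Y}
There is a constant $x_0>0$ such that, in the sector $|y|\le\min(\delta,|x|)$,
\[
|Y(u)|\le x^2e^{-N}\quad\text{if }|x|\le x_0,\qquad\quad |Y(u)|\le\exp\big(C\cN-cNe^{-\pi|x|}\big)\quad\text{if }|x|\ge x_0 .
\]
Moreover $|Y|\le C$ on the real line.
\end{Lemma}
\begin{proof}
The function $\Upsilon(u)=Y(u)\ch(u+i)\ch(u-i)/\ch^2u$ is analytic and bounded for $|y|\le2\delta$. Choose $y_0\in\{\frac32\delta,2\delta\}$ such that both heights $\frac12\pm y_0$ satisfy the hypothesis of lemma \ref{lem:a}(b). By \eqref{eq:Y}, on the lines $y=\pm y_0$ we have $\log|\Upsilon|\le-cNe^{-\pi|x|}+V(x)$, with $\int_JV\le C\cN$ on unit intervals. Since $\log|\Upsilon|$ is below its Poisson integral,
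\[
\log|\Upsilon(u)|\le C\cN-cNe^{-\pi|x|}\qquad(|y|\le\delta).
\]
In particular $|\Upsilon|\le e^{CN}$ for $|u|\le\delta$. The solution of degree $\frac{N-d}2$ vanishes to order at most $N/2$ at $-\frac i2$. Computing $Y$ with this solution, we see that it vanishes to order at least $N$ at $0$. The Schwarz lemma gives $|\Upsilon(u)|\le(C|u|)^N$. Both estimates follow, because $|Y|\le C|\Upsilon|/\min(1,x^2)$. The last claim follows from the first estimate for $|x|\le x_0$, and from proposition \ref{prop:TQ}(a) for $|x|\ge x_0$.
\end{proof}

\subsection{The zeros of the eigenvalue}

Put $\psi=\log|T|-h$ on the strip $|y|\le\frac12$. By \eqref{eq:a} and lemma \ref{lem:kernels}(e), for $0\le y\le\frac12$,
\begin{equation}\label{eq:psiroots}
\psi(u)+b(u)=\log|1+a(u)|+\int\log\Big|\frac{\sh(u-w-i)}{\sh(u-w)}\Big|\,d\nu(w).
\end{equation}
On the real line $|Q(x-i)|^2=|Q(x-i)Q(x+i)|$. With $R=\sum_wr_w\ge0$, equation \eqref{eq:psiroots} therefore becomes
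\begin{equation}\label{eq:star}
G'+R=\log|1+a|-\psi-b .
\end{equation}

A second expression for $\psi$ comes from the Poisson-Jensen formula. The boundary values of $\psi$ are $\frac12\log(1+Y(x))$, and $\psi=O(|x|)$ at infinity. Hence
\begin{equation}\label{eq:PJ}
-\psi(u)=\int\cM(u,w)\,d\sigma(w),\qquad
\cM(u,w)=\frac1{2\cos\pi y'}\log\Big(1+\frac{2\cos\pi y\cos\pi y'}{\cosh\pi(x-x')-\cos\pi(y-y')}\Big).
\end{equation}
The kernel is extended by continuity to $y'=\pm\frac12$. The measure $\sigma$ is invariant under $w\mapsto-w$ and consists of
\begin{itemize}
\item a mass $\cos\pi y'$ at each zero $w$ of $T$ in the open strip;
\item the density $-\frac14\log(1+Y(x'))$ on each of the two boundary lines;
\item if $\gamma>\frac\pi2$, a mass $-\cos(\pi\im u_*)$ at each of the points $\pm u_*$.
\end{itemize}
By \eqref{eq:ham} and lemma \ref{lem:kernels}(e), $\partial_y\psi(\frac i2)=2\pi^2\cE/N$. As $Y$ vanishes to high order at $0$, we may differentiate \eqref{eq:PJ} there:
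\begin{equation}\label{eq:E}
\frac{2\pi\cE}N=\int\cM_0\,d\sigma,\qquad \cM_0(w)=\frac1{\cosh\pi x'-\sin\pi y'}\ge\tfrac12e^{-\pi|x'|}.
\end{equation}

\begin{Lemma}\label{lem:sigma}
One can write $\sigma=\sigma_+-\sigma_-+\sigma_*$, where $\sigma_\pm\ge0$, $\sigma_-$ lives on the boundary lines, and
\[
\int\cM_0\,d\sigma_\pm\le\frac{C\cN}N .
\]
The measure $\sigma_*$ is zero for $\gamma<\frac\pi2$. For $\gamma>\frac\pi2$ it consists of the masses at $\pm u_*$ and at two nearby zeros of $T$. It contributes $O(e^{-cN})$ to \eqref{eq:E}, and $O(e^{-cN-\pi|x|})$ to \eqref{eq:PJ} when $y=0$ or $|x|\ge1$.
\end{Lemma}
\begin{proof}
Let $\sigma_-$ be the negative part of the boundary density. By lemma \ref{lem:Y}, with $t=Ne^{-\pi|x'|}$,
\[
\int\cM_0\,d\sigma_-\le Ce^{-N}+\frac CN\int_0^\infty\min(1,e^{C\cN-ct})\,dt\le\frac{C\cN}N .
\]
For $\gamma>\frac\pi2$, we show in appendix \ref{app:b} that $T$ has zeros within $C|\cos\gamma|^{cN}$ of $\pm u_*$. Near $\pm u_*$ the gradient of $\cM_0(w)\cos\pi y'$ is $O(|\cos\gamma|^{-2})$. That of $\cM(u,w)\cos\pi y'$ is $O(e^{-\pi|x|})$ for the stated $u$. This gives the claims on $\sigma_*$. The bound on $\sigma_+$ then follows from \eqref{eq:E} and $\cE\le\cE_{\max}$.
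\end{proof}

\section{The number of complex roots}\label{sec:apriori}

We now compare \eqref{eq:star} with \eqref{eq:PJ}. The result will be an inequality that bounds $\cN$ by a sublinear function of $\cN$.

\begin{Lemma}\label{lem:mono}
For $0\le x_1<x_2\le X$,
\begin{equation}\label{eq:mono}
G(x_2)-G(x_1)+\int_{x_1}^{x_2}(R+b)\le C\int_0^{X+1}\min\Big(1,\sqrt{\frac{\cN e^{\pi x}}N}\,\Big)\,dx+C\,\frac{\cN e^{\pi X}}N .
\end{equation}
\end{Lemma}
\begin{proof}
We integrate \eqref{eq:star}. For real $x$,
\[
\cM(x,w)=\frac1{\cos\pi y'}\artanh\frac{\cos\pi y'}{\cosh\pi(x-x')}\le\artanh\frac1{\cosh\pi(x-x')} .
\]
So $\int_0^X\cM(x,w)\,dx\le Ce^{\pi(X-|x'|)}$. By lemma \ref{lem:sigma}, the integral of $-\psi$ is at most the last term of \eqref{eq:mono}.

It remains to treat $\log|1+e^{iZ}|$ on an interval $J$ of length at most $1$. Let $\Lambda$ be the minimum of $\rho_N$ on $J$. The integral is always at most $\log2$. If $\Lambda\ge\cN$, cut $J$ into intervals $J_n$ of $\rho_N$-mass $1$, plus a remainder of length at most $1/\Lambda$. On $J_n$, the function $Z$ differs from an affine function of increment $2\pi$ by at most
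\[
\epsilon_n=\int_{J_n}|Z'-2\pi\rho_N|+C|J_n| .
\]
The mean of $\log(|1+e^{it}|+\epsilon)$ over a period is at most $C\sqrt\epsilon$. By the Cauchy-Schwarz inequality and lemma \ref{lem:a}(a),
\[
\int_J\log|1+a|\le\frac{\log2}\Lambda+C\sum_n|J_n|\sqrt{\epsilon_n}\le C\sqrt{\cN/\Lambda}.
\]
Summing over consecutive intervals gives the first term of \eqref{eq:mono}.
\end{proof}

\begin{Proposition}\label{prop:apriori}
$\cN\le C$.
\end{Proposition}
\begin{proof}
Define $X$ by $Ne^{-\pi X}=\sqrt\cN$. Since $\cN\le CN$, $X$ is large. By lemma \ref{lem:mono}, for $0\le x_1<x_2\le X$,
\begin{equation}\label{eq:inner}
G(x_2)-G(x_1)+\int_{x_1}^{x_2}R\le\Omega,\qquad \Omega=C\sqrt\cN .
\end{equation}

We next study $x\ge X$. With $\bar k(t)=\int_{-\infty}^tk$, we have $G(x)=\int\bar k(\re w-x)\,d\nu(w)$. Let $L\ge2$ be a constant to be chosen. Let $\chi$ be a smooth step that rises from $0$ to $1$ on $[X-L,X-L+1]$. Splitting $\nu$ with $\chi$ and $1-\chi$, we write $G=G_1-G_2+G_3$, where
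\[
G_1(x)=\sum_w\chi(\re w)\,\bar k(\re w-x),\qquad G_2(x)=\int\chi(x')\,\bar k(x'-x)\rho_N(x')\,dx' .
\]
The function $G_1$ is nonnegative and decreasing, and $0\le G_2\le Ce^{\pi L}\sqrt\cN$. For $x\ge X$, \eqref{eq:test} and lemma \ref{lem:kernels}(a) give $|G_3(x)|\le C\cN/L$. Put $\epsilon=Ce^{\pi L}\sqrt\cN+C\cN/L$, with $C$ independent of $L$. Then
\begin{equation}\label{eq:outer}
-\epsilon\le G(x)\le G(X)+2\epsilon\quad(x\ge X),\qquad \#\{w:\re w\ge X\}\le CG_1(X)\le C\big(G(X)+\epsilon\big).
\end{equation}

On $[0,X]$, \eqref{eq:inner} gives $G(X)-\Omega\le G\le G(0)+\Omega$. Together with \eqref{eq:outer} and $|G(0)|\le C$, this bounds $\|G\|_\infty$, $\int_0^XR$ and the number of roots beyond $X$ by $C(1+\Omega+\epsilon)$. By lemma \ref{lem:kernels}(c), the roots with $|\re w|\le X$ contribute at most $C\int_0^XR$ to $\cN$. Therefore
\[
\cN\le Ce^{\pi L}\sqrt\cN+C\cN/L .
\]
Taking $L=2C$ completes the proof.
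\end{proof}

\begin{Corollary}\label{cor:apriori}
\begin{itemize}
\item[(a)] Apart from the two zeros in $\sigma_*$, $T$ has no zero with $|y|\le\frac12$ and $|x|\le\ell_N-C$.
\item[(b)] $|F|\le C$. In particular, at most $Ce^{\pi L}$ roots satisfy $\re w\ge\ell_N-L$, for $L\ge0$.
\end{itemize}
\end{Corollary}
\begin{proof}
(a) As $T$ is even, consider a zero $w=\frac i2+u$ with $\im w\ge0$ and $|x|\le\ell_N-C$. In the sector of lemma \ref{lem:Y} we have $|Y|<1$ for such $x$, so $u$ lies outside the sector. Then $w$ contributes at least $ce^{-\pi|x|}$ to $\int\cM_0\,d\sigma_+$. This integral is at most $C/N$, a contradiction if the constant in (a) is large.

(b) Let $0<x_1<x_2\le x_1+1$. By lemma \ref{lem:a}(a), $1+a$ has at least $\int_{x_1}^{x_2}\rho_N-C$ distinct zeros in $(x_1,x_2]$. They are zeros of $TQ$. By lemma \ref{lem:sigma}, $T$ has at most $C$ zeros in $[0,\ell_N+1]$. Hence $F(x_2)-F(x_1)\le C$ for $x_1\le\ell_N$. For $x_1\ge\ell_N$ this inequality is trivial, and it extends to the whole line by symmetry. The averages of $F$ against translates of a smooth bump are bounded, by lemma \ref{lem:kernels}(b). So $F$ is bounded.
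\end{proof}

\section{The quantisation of the energy}\label{sec:quant}

\subsection{A window without complex roots}

Consider a sequence of sizes $N\to\infty$, with parameters $\gamma\to\gamma_*\in[0,\gamma_1]$, eigenvalues such that $\cE\to\cE_*\in\mathbb R$, and solutions $Q$. Call a root \emph{exceptional} if $|\im w|\ge\delta$. By proposition \ref{prop:apriori}, their number is bounded.

\begin{Definition}
The sequence is regular if $F_0$ and the number of exceptional roots are constant, if $\re w-\ell_N$ has a limit in $[-\infty,\infty]$ for each exceptional root, and if $G(\ell_N-L)$ converges for each integer $L$.
\end{Definition}

Every sequence has a regular subsequence. For a regular sequence, there are a constant $L_0$ and numbers $L_N\to\infty$, with $L_N\le\ell_N/2$, such that the window $W=[\ell_N-L_N,\ell_N-L_0]$ is at distance at least $1$ from the real parts of the exceptional roots. We take $L_0$ large.

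\begin{Lemma}\label{lem:window}
Let $x\in W$. Then $|Z'(u)-2\pi\rho_N(u)|\le C$ for $|y|\le\delta$, and
\begin{equation}\label{eq:small}
|a(x+iy)|\le\exp(-cNe^{-\pi x}y)\qquad(0\le y\le\tfrac12).
\end{equation}
The roots with real part in $W$ are real and simple, and they are exactly the zeros of $1+a$ in $W$.
\end{Lemma}
\begin{proof}
The first bound follows from \eqref{eq:Z} as in lemma \ref{lem:a}, since no pole of $K(u-w)$ is now close to $u$. Integrating it in $y$ gives \eqref{eq:small} for $y\le\delta$. For larger $y$, apply the Poisson-Jensen inequality to $a$ in the band between the heights $\frac\delta2$ and $\frac12+y_0$, with $y_0$ as in the proof of lemma \ref{lem:Y}. The boundary values are controlled by lemma \ref{lem:a}(b). The poles in the band are the points $w+i$ with $w$ exceptional, and at most one more on the imaginary axis. They are boundedly many and at distance at least $1$ from $u$. So $\log|a|\le C-cNe^{-\pi x}$ for $\delta\le y\le\frac12$.

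By \eqref{eq:bethe} and \eqref{eq:small}, the roots with real part in $W$ are real. The rest follows from \eqref{eq:a}, from $Z'>0$ and from corollary \ref{cor:apriori}(a).
\end{proof}

For a large integer $L$, choose $X\in[\ell_N-L,\ell_N-L+1]$ with $a(X)=1$. We shall let $N\to\infty$ first and $L\to\infty$ afterwards. The symbols $\to$ and $o(\cdot)$ refer to this double limit, and $o_N(1)$ denotes a quantity that tends to zero for fixed $L$. Let $\nu_>$ and $\nu_<$ be the restrictions of $\nu$ to $\re w>X$ and $\re w<X$.

\begin{Lemma}\label{lem:f}
There is a number $f$ such that $G(\ell_N-L)\to(\pi-\gamma_*)f$, $F(X)\to f$ and
\begin{align}
c_0:=-\int\vartheta(X-w)\,d\nu(w)&\to2(\pi-\gamma_*)(F_0-2f),\label{eq:c0}\\
B:=\iint\vartheta(w-w')\,d\nu_>(w)\,d\nu_<(w')&\to-2(\pi-\gamma_*)f(F_0-f).\label{eq:B}
\end{align}
\end{Lemma}
\begin{proof}
Since $\cN\le C$, lemma \ref{lem:mono} now reads
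\begin{equation}\label{eq:mono2}
G(x_2)-G(x_1)+\int_{x_1}^{x_2}(R+b)\le Ce^{-\pi L/2}\qquad(0\le x_1<x_2\le\ell_N-L).
\end{equation}
Thus $G$ is bounded and, for $x_1\ge\ell_N/2$, decreasing up to an error $o(1)$. It follows that $G(X+\cdot)$ tends locally uniformly to a constant, which we call $(\pi-\gamma_*)f$. By lemma \ref{lem:kernels}(b), $F(X+\cdot)$ tends to $f$ in the weak-$*$ topology of $L^\infty$.

The nonreal roots are at horizontal distance at least $L/2$ from $X$, and $\sum\min(1,|\im w|)\le C$. By lemma \ref{lem:kernels}(a) and corollary \ref{cor:apriori}(b), replacing them by their real parts changes \eqref{eq:Z} near $X$, as well as $c_0$ and $B$, by $O(1/L)$. We make this replacement. An integration by parts in \eqref{eq:Z} shows that $Z'-2\pi\rho_N\to0$ locally uniformly near $X$.

Take $\arg a\in(-\pi,\pi)$. In $W$, the function $\frac1{2\pi}\arg a-F$ has no jumps, and its derivative is $Z'/2\pi-\rho_N$. It is therefore asymptotically constant near $X$. The rapidly oscillating function $\arg a$ tends weakly to $0$ and vanishes at $X$. Hence $F(X)\to f$.

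The constant part of $\vartheta$ gives the right sides of \eqref{eq:c0} and \eqref{eq:B}, since $\nu_>$ and $\nu_<$ have masses $F(X)$ and $F_0-F(X)$. In the terms with $\tilde\vartheta$, put $\tilde F=F-F(X)$ and integrate by parts. Up to sign, they become
\[
2\pi\int K(X-x)\tilde F(x)\,dx\qquad\text{and}\qquad 2\pi\iint_{x>X>x'}K'(x-x')\tilde F(x)\tilde F(x')\,dx\,dx' .
\]
Both kernels are uniformly integrable, and $\tilde F(X+\cdot)$ is bounded and tends weakly to $0$. Both terms therefore vanish in the limit.
\end{proof}

\begin{Lemma}\label{lem:tau}
Let $\tau$ be the analytic function near the segment $[X,X+\frac i2]$ that has real part $\psi+b$ and is real at $X$. Uniformly on the segment,
\[
\tau(u)=-\pi\cE_*\,e^{\pi(u-\ell_N)}+o(e^{-\pi L}).
\]
\end{Lemma}
\begin{proof}
On $|x'|\le\ell_N-L/2$, the measure $\sigma_+-\sigma_-$ reduces to the boundary density, by corollary \ref{cor:apriori}(a). This density is $O(\exp(-cNe^{-\pi|x'|}))$, and $O(x'^2e^{-N})$ near $0$. It contributes $o(1/N)$ to \eqref{eq:E} and $o(e^{-\pi L})$ to \eqref{eq:PJ}. By symmetry, \eqref{eq:E} then gives
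\[
\int_{x'>\ell_N-L/2}2e^{-\pi x'}\,d\sigma=\frac{\pi\cE_*+o(1)}N .
\]
For these $x'$ and for $|x-X|\le1$, we have $\cM(u,w)=2e^{\pi(x-x')}\cos\pi y+O(e^{2\pi(x-x')})$. Also $\int e^{-\pi|x'|}d\sigma_\pm\le C/N$, and the part $x'<-\ell_N+L/2$ contributes $o_N(1)$. So
\[
\psi(u)+\pi\cE_*\,e^{\pi(x-\ell_N)}\cos\pi y=o(e^{-\pi L})
\]
on the rectangle $|x-X|\le1$, $|y|\le\frac12$. The left side is harmonic. Its values on the top and bottom sides are $\frac12\log(1+Y)$, which is $o(e^{-\pi L})$ together with its derivatives, by lemma \ref{lem:Y} and Cauchy's estimates. Its gradient is therefore $o(e^{-\pi L})$ on the segment. Since $b$ and $\nabla b$ are $o_N(1)$ there, the claim follows.
\end{proof}

\subsection{The product of the Bethe equations}

\begin{Proposition}\label{prop:flux}
For a regular sequence, the number $m$ defined by $\pi m=(\pi-\gamma_*)(1-F_0+2f)$ is an integer, $m\le1$, and
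\begin{equation}\label{eq:flux}
\cE_*\in\frac{\pi-\gamma_*}\pi f^2-\frac1{24}+\mathbb Z .
\end{equation}
\end{Proposition}
\begin{proof}
From \eqref{eq:a},
\[
a(u)=\exp i\Big(2N\Theta(u)-\vartheta(2u)+\sum_w\vartheta(u-w)\Big).
\]
At $u=X$, lemma \ref{lem:kernels}(d) shows that $-\vartheta(2X)-c_0\in2\pi\mathbb Z$. By \eqref{eq:c0} this number tends to $2\pi m$, so $m$ is an integer. Next,
\begin{equation}\label{eq:m}
\pi m=\pi-\gamma_*+2\lim\big(G(\ell_N-L)-G(0)\big).
\end{equation}
By \eqref{eq:mono2} and $\int_0^\infty b=-\gamma/2$, the limit is at most $\gamma_*/2$. Hence $m\le1$.

Multiply the equations $-a(w)=1$ over the roots with $\re w>X$. The factors that involve two different such roots cancel in pairs, and each diagonal factor is $-1$. Therefore
\[
\Sigma=\sum_{\re w>X}\Big(2N\Theta(w)+c_0+\vartheta(2X)-\vartheta(2w)+\sum_{\re w'<X}\vartheta(w-w')\Big)\in2\pi\mathbb Z ,
\]
where we have added an element of $2\pi\mathbb Z$ to each term. For fixed $L$ the outer sum has boundedly many terms, so the differences $\vartheta(2X)-\vartheta(2w)$ contribute $o_N(1)$.

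To evaluate $\Sigma$, define for $\re w\ne X$
\[
\Psi(w)=\int_{X-i/2}^{X+i/2}\Theta(u-w)\,\rho_N(u-\ih)\,du .
\]
Write $\vartheta$ in terms of $\Theta$, shift the two contours by $\pm\frac i2$, and use $\rho_N(u+i)=-\rho_N(u)$. This shows that $\Psi(w)=\int_X^\infty\vartheta(x-w)\rho_N(x)\,dx$ for real $w$. By lemma \ref{lem:kernels}(d) and analytic continuation,
\[
\Psi(w)=\begin{cases}\int_X^\infty\vartheta(x-w)\rho_N(x)\,dx,&\re w<X,\\[3pt]
2N\Theta(w)+\int_{-\infty}^X\vartheta(w-x)\rho_N(x)\,dx,&\re w>X.\end{cases}
\]
Now replace each sum over roots by an integral against $\nu+\rho_N\,dx$. As $\vartheta$ is odd, $\int_X^\infty\Psi\rho_N=0$. With $r=\int_X^\infty\rho_N$, we obtain
\begin{equation}\label{eq:Sigma}
\Sigma=c_0\big(r+F(X)\big)+\int\Psi\,d\nu+B+o_N(1).
\end{equation}

Let $\Xi(u)=\int\Theta(u-w)\,d\nu(w)$. The two halves of the segment in the definition of $\Psi$ give conjugate contributions, so
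\[
\int\Psi\,d\nu=-2\re\int_X^{X+i/2}\Xi(u-\ih)\,\rho_N(u)\,du .
\]
By \eqref{eq:psiroots}, the real part of $i\,\Xi(u-\frac i2)$ is $\psi+b-\log|1+a|$. At $u=X$ we have $2\re\Xi(X-\frac i2)=c_0$ and $a(X)=1$. Hence, on the segment,
\[
\Xi(u-\ih)=\frac{c_0}2-i\tau(u)+i\log(1+a(u)).
\]
We integrate the three terms, using $\rho_N(u)=2e^{\pi(\ell_N-u)}+o_N(1)$.
\begin{itemize}
\item The constant gives $-c_0r+o_N(1)$.
\item By lemma \ref{lem:tau}, the term with $\tau$ gives $2\pi\cE_*+o(1)$.
\item In the last term, put $t=2\pi\rho_N(X)y$. By lemma \ref{lem:window}, $a(X+iy)\to e^{-t}$ and $|a|\le e^{-ct}$. The term tends to $\frac1\pi\int_0^\infty\log(1+e^{-t})\,dt=\frac\pi{12}$.
\end{itemize}
Inserting these values and lemma \ref{lem:f} in \eqref{eq:Sigma}, we find
\[
\Sigma\to2\pi\cE_*+\frac\pi{12}-2(\pi-\gamma_*)f^2 .
\]
Since $\Sigma\in2\pi\mathbb Z$, this proves \eqref{eq:flux}.
\end{proof}

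The integer $m$ records the complex roots that lie to the left of the window. To control it, we use the freedom in the choice of $Q$.

\begin{Proposition}\label{prop:rational}
Let $N\to\infty$, $\gamma\to\gamma_*$ and $\cE\to\cE_*$ as above. Then $\cE_*-\Delta_{1,d+1}+\cc/24$, evaluated at $\gamma_*$, is rational.
\end{Proposition}
\begin{proof}
Choose solutions $Q$ and a regular subsequence. Since $1-F_0=\pm(d+1)$, proposition \ref{prop:flux} gives
\begin{equation}\label{eq:msq}
\cE_*-\Delta_{1,d+1}+\frac\cc{24}\in\frac{\pi(m^2-1)}{4(\pi-\gamma_*)}+\frac12\mathbb Z .
\end{equation}
If $\gamma_*/\pi$ is rational, we are done. Suppose it is irrational. The left side of \eqref{eq:msq} does not depend on the choice of $Q$ or of the subsequence, so neither does $m^2$. We claim that $m$ takes two different values. These values are then opposite and at most $1$, so $m^2=1$ and the proposition follows.

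Suppose instead that $m$ is always the same. Then so is the limit in \eqref{eq:m}, which we call $g$. Fix a large integer $j$. For each $N$, choose $Q$ vanishing at $\ell_N-2j+\frac{i\omega}2$. This is possible because $z$ is real at that point. Pass to a regular subsequence and apply \eqref{eq:mono2} between $\ell_N-L$ and $\ell_N-j$, with $L\to\infty$. The prescribed root contributes at least $c$ to $\int R$, by lemma \ref{lem:kernels}(c). So if $j$ is large, there are arbitrarily large $N$ with a solution $Q$ such that
\[
G(\ell_N-j)-G(0)\le g-c/2 .
\]
Choose one such $N=N_j$ for each $j$, with $\ell_{N_j}\ge2j$, and take a regular subsequence of the resulting sequence. Applying \eqref{eq:mono2} between $\ell_N-j$ and $\ell_N-L$ shows that its limit in \eqref{eq:m} is at most $g-c/2$. This is a contradiction.
\end{proof}

\section{The continuation in $\beta$ and the degeneracies}\label{sec:deg}

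\subsection{The Hamiltonian}

We can now prove theorem \ref{thm:main}. Fix $j$ and $\gamma_1\in(\frac\pi2,\pi)$. Let $\cE_j$ be the scaled energy of $E_j$, and
\[
\Phi_N(\gamma)=\cE_j-\Delta_{1,d+1}+\frac\cc{24}-n_j .
\]
This function is continuous on $[0,\gamma_1]$, and $\Phi_N(\frac\pi2)\to0$ by proposition \ref{prop:free}. Let $\epsilon>0$ be irrational, and suppose that $\max|\Phi_N|\ge\epsilon$ for infinitely many $N$. By the intermediate value theorem, $|\Phi_N|$ then takes the value $\epsilon$. By density, there are $\gamma_N$ with $\pi/\gamma_N$ irrational such that $|\Phi_N(\gamma_N)|\to\epsilon$. Along a subsequence, $\gamma_N$ and $\Phi_N(\gamma_N)$ converge. The limit $\pm\epsilon$ is rational by proposition \ref{prop:rational}, a contradiction. Hence $\Phi_N\to0$ uniformly on $[0,\gamma_1]$, and theorem \ref{thm:main} is proved. \hfill$\square$

\subsection{The double-row matrix}

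The physical range of the anisotropy corresponds to $u=iy$ with $|y|<\frac12$.

\begin{Corollary}
Fix $\gamma\in(0,\pi)$ with $\gamma\neq\frac\pi2$, and $|y|<\frac12$ with $iy\ne\pm u_*$. Order the eigenvalues $T_j$ of $\mathbf D(iy)$ on $V_N^d$ by decreasing modulus. For each $j$,
\[
\log|T_j|=h(iy)-\frac{2\pi\cos\pi y}N\Big(\Delta_{1,d+1}-\frac\cc{24}+n_j\Big)+o\Big(\frac1N\Big).
\]
\end{Corollary}
\begin{proof}
The estimates below are uniform near the given $\gamma$, so by continuity we may take $\omega$ irrational. If $\cE$ is bounded, the part $|x'|\le\ell_N/2$ of $\sigma$ is negligible, as in lemma \ref{lem:tau}. On the rest, $\cM(iy,w)/\cM_0(w)\to\cos\pi y$. Hence $N\psi(iy)=-2\pi\cE\cos\pi y+o(1)$.

Conversely, suppose only that $\psi(iy)\ge-C/N$. We have $\cM(iy,w)\ge ce^{-\pi|x'|}$, and $|\cos\gamma|$ is bounded below. The proofs of lemma \ref{lem:sigma} and appendix \ref{app:b} therefore work with $\cM(iy,\cdot)$ in place of $\cM_0$. They give $\int e^{-\pi|x'|}d\sigma_+\le C\cN/N$, which is all that proposition \ref{prop:apriori} uses. Thus $\cN\le C$. Since $\gamma\ne\frac\pi2$, the first bound of lemma \ref{lem:Y} holds, with $|u|^2$ for $x^2$, on a full disc around $0$. So $T$ has no zero near $\frac i2$, and \eqref{eq:E} shows that $\cE$ is bounded. The leading eigenvalues of $\mathbf D(iy)$ are therefore those of the low-lying states, and theorem \ref{thm:main} applies.
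\end{proof}

\subsection{The irreducible modules}

\begin{Corollary}
Let $\gamma=\pi(p'-p)/p'$, with $2\le p<p'$ coprime, and let $s=d+1<p'$. The scaled energies of $H_N$ on the irreducible quotient of $V_N^d$ converge, in order and with multiplicities, to the exponents of the minimal model character
\[
\frac{\qq^{-\cc/24}}{\prod_{n\ge1}(1-\qq^n)}\sum_{n\in\mathbb Z}\big(\qq^{\Delta_{1,s+2np'}}-\qq^{\Delta_{1,-s+2np'}}\big).
\]
\end{Corollary}
\begin{proof}
Let $s_0,s_1,s_2,\ldots$ be the sequence $s,\,2p'-s,\,2p'+s,\,4p'-s,\ldots$, and let $I_n$ be the irreducible quotient of $V_N^{s_n-1}$. There are exact sequences $0\to I_{n+1}\to V_N^{s_n-1}\to I_n\to0$ \cite{RSA}. By theorem \ref{thm:main}, the scaled energies on $I_n$ are at least $\Delta_{1,s_n}-\cc/24+o(1)$, and this bound tends to infinity with $n$. Below any fixed level, the spectrum on $I_0$ is thus a finite alternating sum of spectra of standard modules. It converges to the exponents of $\sum_n(-1)^n\chi_{1,s_n}$, which is the stated series because $\Delta_{1,s}+s=\Delta_{1,-s}$.
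\end{proof}

\section{Conclusion}

We have shown that the conformal selection rules of critical dense polymers hold for every $-2<\beta\le2$: in each sector with $d$ defects, the low-lying eigenvalues and their degeneracies are those of $\chi_{1,d+1}$. The statement is asymptotic, unlike the exact rules at $\beta=0$, and some questions remain. The convergence is proved level by level, without a rate. We have not proved the bound on high levels that would let one take the limit inside the trace ${\rm tr}\,\qq^{\cE}$. We have also not treated the boundary conditions of Kac label $r>1$ \cite{PRZ,MRR}, nor the action of the Virasoro algebra. The arguments of sections \ref{sec:roots} to \ref{sec:quant} rely mainly on Baxter's equation and on the bound of proposition \ref{prop:TQ}, so they may be useful for other boundary conditions.

\bigskip\bigskip
\noindent{\LARGE\bfseries Appendices}
\appendix

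\section{The computation of the kernels}\label{app:a}

We prove lemma \ref{lem:kernels}. For $0\le t\le\omega$ and $\xi\ne0$, the Fourier transforms of $\log|\sh(x+it)|$ and of $\rho_N$ are
\begin{equation}\label{eq:FT}
-\pi\,\frac{\cosh((\frac\omega2-t)\xi)}{\xi\sinh(\omega\xi/2)}\qquad\text{and}\qquad\frac N{\cosh(\xi/2)} .
\end{equation}
The first is even and $\omega$-periodic in $t$. Uniformly in $\gamma\le\gamma_1$, we have $|\sh u|\ge|x|$ and $|\sh u|\ge c\,{\rm dist}(u,i\omega\mathbb Z)$.

\medskip\noindent(a) For $x>0$,
\[
i\tilde\vartheta(u)=\log\frac{1-e^{-2\gamma(u+i)}}{1-e^{-2\gamma(u-i)}},\qquad K(u)=\frac{\gamma\cos\gamma}{\pi\sin\gamma}\,\frac1{\sh(u+i)\sh(u-i)} .
\]
Thus $|\tilde\vartheta|\le C\gamma/(e^{2\gamma x}-1)\le C/x$, and $|\sh^{-2}u|\le x^{-2}$. The bounds on the derivatives follow from Cauchy's estimates. The function $\lambda$ is bounded apart from its logarithmic singularities. Finally, $\re K(x-w)$ is the average of the two functions
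\[
\frac\gamma\pi\,\frac{\sin2\gamma t}{\cosh2\gamma(x-x')-\cos2\gamma t},\qquad t=1\pm y' .
\]
Each has constant sign and integral $1-2t/\omega$, if $t$ is reduced to $(0,\omega)$.

\medskip\noindent(b) As $k=\log|\sh(x+i)/\sh x|$, \eqref{eq:FT} gives
\[
\frac1{\hat k(\xi)}=\frac\xi{2\pi}\Big(\coth\frac\xi2+\coth\frac{(\omega-1)\xi}2\Big),\qquad
\xi\coth\frac{t\xi}2=\frac2t+\int_{\mathbb R}\frac{\pi(1-\cos\xi x)}{t^2\sinh^2(\pi x/t)}\,dx .
\]
Hence $\hat k(0)=\pi-\gamma$, and
\[
\tilde g(x)=\frac{g(x)}{\pi-\gamma}+\int\big(2g(x)-g(x+t)-g(x-t)\big)\kappa(t)\,dt
\]
with $0\le\kappa(t)\le C/t^2$. Both bounds on $\tilde g$ follow.

\medskip\noindent(c) We have
\[
|1+\sh^{-2}(x-w)|\le1+\frac1{\sh^2(x-x')+\sin^2(\gamma y')/\sin^2\gamma},
\]
and $|\sin\gamma y'|/\sin\gamma\ge c|y'|$. So $r_w\ge0$, and $r_w\ge c$ for $|x-x'|\le c\min(1,|y'|)$.

\medskip\noindent(d) The transforms of $\Theta'/2\pi$ and of $-\vartheta'/2\pi$, including the jump at $0$, are
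\[
\frac{\sinh((\omega-1)\xi/2)}{\sinh(\omega\xi/2)}\qquad\text{and}\qquad\frac{2\sinh((\omega-1)\xi/2)\cosh(\xi/2)}{\sinh(\omega\xi/2)} .
\]
This gives the first identity, both sides being odd. By \eqref{eq:FT}, for $0<y<1$ the expression to be bounded equals
\[
-2N\artanh\frac{\sin\pi y}{\cosh\pi x}+2N\,\mathbf 1_{y>\omega-1}\artanh\frac{\sin\pi(y-\omega+1)}{\cosh\pi x}.
\]
In the given range, $\sin\pi y\ge c$. If $y>\omega-1$, then also
\[
\sin\pi y-\sin\pi(y-\omega+1)=2\sin\tfrac{\pi(\omega-1)}2\,\cos\pi\big(y-\tfrac{\omega-1}2\big)\ge c .
\]
The bound follows, since $\artanh$ has derivative at least $1$.

\medskip\noindent(e) We have
\[
\frac{\alpha(u)}{z+\cos\gamma}=\frac{\sh^{2N+1}(u+\frac i2)}{2\sh u\,\ch u\,\ch(u-\frac i2)} .
\]
Let $b_t(u)$ be the Poisson integral of $\log|\sh(x+it)|$, placed on both boundary lines, minus $\log|\sh(u+it-\frac i2)|$. The factor $\ch u$ contributes nothing, so
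\[
h-\log|\alpha|=2Nb_1+b,\qquad b=b_1-b_{1/2}-b_{\omega/2}.
\]
For $0\le y\le\frac12$, the transform of $b_t$ in $x$ is
\[
\pi\,\frac{\sinh((\frac{\omega+1}2-t)\xi)\,\sinh((\frac12-y)\xi)}{\xi\,\sinh(\omega\xi/2)\cosh(\xi/2)} .
\]
Comparison with \eqref{eq:FT} identifies $2Nb_1$ with the integral in the statement. At $\xi=y=0$ we read $\int b_t=\frac\gamma2(\omega+1-2t)$. So $\int_{\mathbb R}b=-\gamma$, and $b$ is even on the real line. The values of $\partial_yb_t(\frac i2)$ for $t=1,\frac12,\frac\omega2$ are $-2I(\omega)$, $-\pi$ and $2I(\omega/2)-2I(\omega)$. They add up to
\[
\partial_y(2Nb_1+b)(\ih)=\pi-4NI(\omega)-2I(\omega/2)=\frac{2\pi}vE_\infty .
\]
For bounded $y$ and $|x|\ge1$, the derivatives $\partial_y$ and $\partial_x^2$ of $\log|\sh u|$ and $\log|\ch u|$ are $O(x^{-2})$, uniformly in $\gamma$, and so are their further derivatives. The Poisson kernel is even and decays exponentially. This gives the decay of $b$ and $\nabla b$. Near $x=0$, $b$ is bounded apart from a logarithmic singularity.

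\section{The zeros near $\pm u_*$}\label{app:b}

Let $\gamma>\frac\pi2$ and $\varepsilon=|\cos\gamma|$, so that $\varepsilon\le|\cos\gamma_1|<1$. We show that $T$ has a zero within $C\varepsilon^{cN}$ of $u_*$. The case of $-u_*$ follows by symmetry. Both $\cos(\pi\im u_*)$ and $|u_*-\frac i2|$ are comparable to $\varepsilon$.

Let $h'$ be the Poisson integral of $\log|\alpha(x+\frac i2)|$ on both boundary lines. By (T2), $|T(u_*)|=2\varepsilon|\cot\gamma|^{2N}$. On the boundary, $|\alpha(x+\frac i2)|\ge\varepsilon\,|\sh(x+i)\sh x|^N$. Since $\log|\sh(u+\frac i2)\sh(u-\frac i2)|$ is subharmonic, it follows that
\[
h'(u_*)\ge\log\varepsilon+N\log(\varepsilon/\sin^2\gamma).
\]
Hence
\begin{equation}\label{eq:lowerb}
h'(u_*)-\log|T(u_*)|\ge N\log(1/\varepsilon)-C .
\end{equation}

Let $\sigma'$ be the positive measure made of all the zeros of $T$ and of the positive part of the boundary density. The left side of \eqref{eq:lowerb} is at most $\int\cM(u_*,w)\,d\sigma'(w)$. The masses at $\pm u_*$ contribute $O(1/\varepsilon)$ to \eqref{eq:E}, and $\int\cM_0\,d\sigma_-\le C\cN/N\le C$. Therefore $\int\cM_0\,d\sigma'\le C/\varepsilon$.

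Let $\mathcal D$ be the disc with centre $u_*$ and radius $c\varepsilon$, with $c$ small. Each zero in $\mathcal D$ contributes at least $c/\varepsilon$ to the last integral, so $\mathcal D$ contains at most $C$ zeros. Outside $\mathcal D$ we have $|w-\frac i2|\le C|w-u_*|$, and so $\cM(u_*,w)\le C\varepsilon\,\cM_0(w)$. Thus
\[
N\log(1/\varepsilon)\le C+\sum_{w\in\mathcal D,\ T(w)=0}\log\frac{C\varepsilon}{|w-u_*|}.
\]
The sum has at most $C$ terms. For large $N$, one of these zeros therefore satisfies $|w-u_*|\le C\varepsilon^{cN}$. \hfill$\square$

\end{document}
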